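# KPZ universality for one-dimensional exclusion processes, up to the tail exponent 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stationary height function of a large class of non-integrable exclusion processes on $\mathbb Z$ converges to the KPZ fixed point. The rates are fixed, and no parameter is assumed small. The class contains every irreducible jump law with finite variance and nonzero mean, and the asymmetric long-jump laws $c_\pm|z|^{-1-\alpha}$ for every $\alpha>3/2$. An arbitrary local reversible exchange dynamics may be added. We also prove the strong-coupling limit conjectured by Gonçalves and Jara for the critical fractional Burgers equation, for the solutions that arise from exclusion processes. The main tool is a comparison principle: among height-monotone exclusion processes with a given drift, TASEP has the smallest height variance, and the excess variance controls all multi-time distributions.

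## 1. Results

### 1.1 The model

Let $p:\mathbb Z\to[0,\infty)$ satisfy $p(0)=0$, $\sum|z|p(z)<\infty$ and $m:=\sum zp(z)>0$. (Negative $m$ follows by reflection.) Let $w_0\ge0$ be a local function on $\{0,1\}^{\mathbb Z}$ that does not depend on $\eta(0),\eta(1)$. Write $w_x$ for its translates and $\|w\|$ for its maximum. We consider the generator

$$Lf(\eta)=\sum_{x,z}p(z)\eta(x)(1-\eta(x+z))\,[f(\eta^{x,x+z})-f(\eta)]+\sum_xw_x(\eta)\,[f(\eta^{x,x+1})-f(\eta)],$$

where $\eta^{x,y}$ is $\eta$ with the values at $x,y$ exchanged. The usual exclusion process is the case $w=0$. For $w\ne0$ the process need not be attractive or of gradient type.

Start from the invariant Bernoulli measure of density $\rho\in(0,1)$, and put $\chi=\rho(1-\rho)$. The height function is defined by $h_0(0)=0$, by $h_t(x-1)-h_t(x)=\eta_t(x)$, and by letting $h_t(x)-h_0(x)$ be the net current across the bond $(x,x+1)$. Set

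$$\tau_N=\frac{N^{3/2}}{m\sqrt{8\chi}},\qquad X=\lfloor m(1-2\rho)\tau_Nt+Nx\rfloor,\qquad \mathfrak h_N(t,x)=\frac{m\chi\tau_Nt-\rho X-h_{\tau_Nt}(X)}{\sqrt{\chi N/2}}.$$

Let $\mathfrak h(t,x)$ be the KPZ fixed point [MQR] started from a two-sided Brownian motion of variance $2|x|$.

Call $p$ *unimodal* if $p(z)$ and $p(-z)$ are both nonincreasing in $z\ge1$.

**Theorem 1 (universality).** *Assume that*

- *(A1) the support of $p$ generates the group $\mathbb Z$;*
- *(A2) $\sum_{|z|>r}p(z)=o(r^{-3/2})$ as $r\to\infty$;*
- *(A3) $\sum z^2|p(z)-p_0(z)|<\infty$ for some unimodal $p_0\ge 0$, possibly zero.*

*Then, for every $w$, every $\rho\in(0,1)$ and all $t_1,\dots,t_k\ge0$,*

$$(\mathfrak h_N(t_i,\cdot))_{i\le k}\Longrightarrow(\mathfrak h(t_i,\cdot))_{i\le k}\qquad (N\to\infty)$$

*in the topology of locally uniform convergence.*

Conditions (A2) and (A3) hold for every $p$ of finite variance. They also hold for $p(\pm z)=c_\pm z^{-1-\alpha}$ with $\alpha>3/2$. The exponent $3/2$ cannot be lowered: for $\alpha<3/2$, Gonçalves and Jara [GJ] obtain a Gaussian limit on the shorter time scale $N^\alpha$.

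In particular, the current along a characteristic has $t^{1/3}$ fluctuations with the Baik–Rains limit law. We also obtain the following.

**Corollary.** *Assume (A1)–(A3) and $w=0$. Let $Q_t$ be a second-class particle started at the origin. Then $(Q_{\tau_N}-m(1-2\rho)\tau_N)/N$ converges in law to the same Prähofer–Spohn distribution as for TASEP.*

Theorem 1 rests on a non-asymptotic result. Choose $R$ such that $w_y$ does not depend on $\eta(x),\eta(x+1)$ when $|y-x|>R$. We use the condition

$$p(\pm z)-p(\pm(z+1))\ \ge\ \|w\|\,\mathbf 1_{\{2\le z\le R\}}\qquad\text{for all }z\ge1.\tag{M}$$

For $w=0$ this says that $p$ is unimodal. For $0\le t_1\le\dots\le t_n$, $x_j\in\mathbb Z$ and real $\theta_j$ with $\sum\theta_j=0$, write

$$\Phi_L=\mathbb E\exp\Big(i\sum_j\theta_jh_{t_j}(x_j)\Big),\qquad \sigma_L^2(t,x)=\operatorname{Var}h_t(x).$$

Let $T$ denote TASEP with jump rate $m$, and put

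$$\varepsilon_N=\frac{1}{m\sqrt N}\Big(\|w\|+\sum_zp(z)\,|z|\min(|z|,N)\Big).$$

Summation by parts shows that (A2) implies $\varepsilon_N\to0$.

**Theorem 2 (comparison with TASEP).** *Assume (M).*

*(a) For all $t,x$ we have $\sigma_L^2(t,x)\ge\sigma_T^2(t,x)$. Moreover,*

$$|\Phi_L-\Phi_T|\le\frac12\sum_{j<k}|\theta_j\theta_k|\,(\sigma_L^2-\sigma_T^2)(t_k-t_j,\,x_k-x_j).$$

*(b) If $N\ge1$, $\varepsilon_N\le1/8$, $mt\le KN^{3/2}$ and $|x-m(1-2\rho)t|\le KN$, then*

$$\sigma_L^2(t,x)-\sigma_T^2(t,x)\le C(\rho,K)\,N\varepsilon_N^{1/3}.$$

The constant does not depend on the rates, so we can also treat the critical exponent. Take $\rho=1/2$, $w=0$ and $p(z)=|z|^{-5/2}+m\mathbf 1_{\{z=1\}}$ for $z\neq0$. Let $\mathcal Y^m$ be any subsequential limit, in the sense of finite-dimensional distributions, of the density fields

$$\mathcal Y_t^{m,N}(f)=N^{-1/2}\sum_x\big(\eta_{tN^{3/2}}(x)-\tfrac12\big)f(x/N).$$

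This is the construction in [GJ, §6.2] of stationary energy solutions of the critical fractional Burgers equation

$$d\mathcal Y=\mathcal S\mathcal Y\,dt+m\nabla\mathcal Y^2dt+\sqrt{-\mathcal S/2}\,d\mathcal W,$$

where $\mathcal S$ is a positive multiple of $-(-\Delta)^{3/4}$.

**Theorem 3 (strong coupling).** *Let $\mathcal Z_t=8^{-1/2}\partial_x\mathfrak h(\sqrt2\,t,\cdot)$. For $t_1,\dots,t_k\ge0$ and $f_1,\dots,f_k\in C_c^\infty(\mathbb R)$ there is $C$ such that, for every $m>0$ and every choice of $\mathcal Y^m$,*

$$\Big|\mathbb E\,e^{i\sum_j\mathcal Y^m_{t_j/m}(f_j)}-\mathbb E\,e^{i\sum_j\mathcal Z_{t_j}(f_j)}\Big|\le Cm^{-1/3}.$$

This is the limit $m\to\infty$ conjectured in [GJ, §6.1]. That conjecture also asserts uniqueness of energy solutions, which we neither prove nor need. We do not treat deterministic initial data or tightness in the time variable.

### 1.2 Previous results

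Convergence to the KPZ fixed point is known for TASEP by Matetski, Quastel and Remenik [MQR], and for nearest-neighbour ASEP by Aggarwal, Corwin and Hegde [ACH]. Both proofs use integrability.

Quastel and Sarkar [QS] introduced a comparison with TASEP by energy estimates. They stated convergence for finite-range $p$ from a class of random initial data. The more recent account of Dauvergne and Zhang [DZ] records that result for a TASEP-perturbative regime, and the overview in [Mo] lists TASEP and ASEP as the established cases. We do not use [QS]. Even its original statement does not cover infinite range or speed change.

For fixed finite-range $p$, Quastel and Valkó [QV] proved that the diffusivity has order $t^{1/3}$ in the Laplace-transform sense. For long jumps, KPZ behaviour above $\alpha=3/2$ was predicted by Bernardin, Gonçalves and Sethuraman [BGS]. To our knowledge no scaling limit was known there at fixed asymmetry.

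The proofs of Theorems 1–3 use two external results, both about TASEP.

- **(T1)** The conclusion of Theorem 1 holds for TASEP. See [MQR] for $\rho=1/2$, and the main theorem of [ACH] for every $\rho$.
- **(T2)** For rate-one TASEP, $\operatorname{Var}h_t(\lfloor(1-2\rho)t\rfloor)\le C_\rho(1+t)^{2/3}$. See Balázs and Seppäläinen [BS].

### 1.3 Method

Under (M) the dynamics preserves the order of height functions. On increasing functions, the difference between the TASEP generator and $L$ has a sign. So does the effect of adding symmetric nearest-neighbour jumps at rate $\nu$. The process is therefore sandwiched between TASEP and a more viscous version of itself.

For $\nu$ slightly smaller than $\sqrt N$, the viscous process is close to ASEP by an energy estimate. A deterministic inequality then shows that this ASEP is close to TASEP. Finally, analytic continuation in the rates removes (M).

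Several ingredients have precedents. Order-preserving couplings for decreasing rates appear in [FLS, BLM]. The quadratic bound in Lemma 3 is a form of the sector condition [V], used with Duhamel's formula in [QS]. Theorem 2(a) is modelled on Newman's inequality for associated variables [N]. Proposition 6 is an analogue of Kuznetsov's vanishing-viscosity estimate [K].

In Sections 2–6 we rescale time so that $m=1$.

## 2. Rings and monotonicity

We work on a ring of $M$ sites and then let $M\to\infty$ with all other parameters fixed. On the ring we modify $p$: for each $|z|>M/4$, delete $p(z)$ and add $|z|p(z)$ to $p(\operatorname{sgn}z)$. This operation is linear. It preserves the mean, the first absolute moment and, for large $M$, condition (M). It does not increase $\varepsilon_N$, nor $\sum z^2|p(z)|$ for signed $p$. We keep the notation $p$.

Let $\mathbb H$ be the set of $h:\mathbb Z\to\mathbb Z$ such that $\eta(x)=h(x-1)-h(x)$ is $\{0,1\}$-valued and $M$-periodic. If $\eta(x)=1$ and $\eta(x+z)=0$, let $h^{x,z}$ be the height after the jump $x\to x+z$:

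$$h^{x,z}=h+\mathbf 1_{[x,x+z)+M\mathbb Z}\quad(z>0),\qquad h^{x,z}=h-\mathbf 1_{[x+z,x)+M\mathbb Z}\quad(z<0).$$

Otherwise let $h^{x,z}=h$. Put $\nabla_{x,z}f(h)=f(h^{x,z})-f(h)$. With sums over $x$ taken modulo $M$, the generator is

$$L=\sum_zp(z)J_z+S_w,\qquad J_z=\sum_x\nabla_{x,z},\qquad S_w=\sum_xw_x(\nabla_{x,1}+\nabla_{x+1,-1}).$$

TASEP is $T=J_1$. All functions on $\mathbb H$ below grow at most linearly in $h(0)$. We write $E$ for the average over Bernoulli$(\rho)$ configurations with $h(0)=0$.

**Lemma 1.** *As $M\to\infty$, the ring versions of $\Phi_L$ and $\sigma_L^2(t,x)$ converge to those on $\mathbb Z$.*

*Proof.* Use the graphical construction, with the same clocks and initial variables on $(-M/2,M/2]$. On $\mathbb Z$, the number of clock rings that could move a particle across a given bond by time $t$ is Poisson with mean $t(\|w\|+\sum|z|p(z))$. The outcome of each is determined by a finite backward cluster, because that cluster is dominated by a branching process with bounded rates and offspring. With probability tending to one, these clusters are unaffected by the periodization and the modification of $p$. The same Poisson bound holds on every ring and gives uniform integrability. ∎

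Order $\mathbb H$ pointwise.

**Lemma 2.** *Under (M), $e^{tL}$ maps increasing functions to increasing functions. The same holds with $p(z)$ replaced by $p(-z)$.*

*Proof.* Comparable heights have the same particle number. If the ring is empty or full, nothing moves. Otherwise, any $h\le h'$ are joined by a chain of unit right jumps.

Indeed, if $h\neq h'$, it suffices to find $x$ with $h(x)<h'(x)$, $\eta(x)=1$ and $\eta(x+1)=0$. This is immediate if $h<h'$ everywhere. If not, a maximal interval $[a,b]$ on which $h<h'$ has $\eta(a)=1$ and $\eta(b+1)=0$, so it contains such an $x$.

We may therefore take $h'=h^{x,1}\ne h$. We couple the jumps from $h$ and $h'$ so that the order holds after one step. An unpaired right jump of $h'$, or left jump of $h$, is harmless.

1. Jumps between $x$ and $x+1$ are left unpaired. They make the two heights equal.

2. The $p$-jumps involving neither $x$ nor $x+1$ are performed together.

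3. For another site $y$ that is empty, pair the $p$-jump $x\to y$ of $h$ with $x+1\to y$ of $h'$. If $y$ is occupied, pair $y\to x+1$ of $h$ with $y\to x$ of $h'$. Paired jumps make the heights equal. The shorter jump, of length $z$, has a surplus rate $p(\pm z)-p(\pm(z+1))\ge0$. In all four cases it is a right jump of $h'$ or a left jump of $h$.

4. A $w$-exchange across $(x-1,x)$ or $(x+1,x+2)$ is a right jump of $h'$ or a left jump of $h$.

5. For $|y-x|\ge2$, pair the $w$-exchanges across $(y,y+1)$ at the smaller of their two rates. The remaining rate is at most $\|w\|$, and is zero if $|y-x|>R$.

   If a right jump of $h$ remains, pair it with the surplus jump of $h'$ from $x+1$ to $y+1$ (when $y>x$), or from $y$ to $x$ (when $y<x$). If a left jump of $h'$ remains, pair it with the surplus jump of $h$ from $y+1$ to $x+1$, or from $x$ to $y$, respectively.

   Each of these surplus jumps has length $|y-x|$ and crosses $(y,y+1)$, so the order is kept. Its rate suffices by (M), and different $y$ use different surplus jumps.

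Thus $I+L/\Lambda$ preserves increasing functions for large $\Lambda$. So does $e^{tL}=e^{-\Lambda t}e^{\Lambda t(I+L/\Lambda)}$. The argument used only (M), which is symmetric under $z\mapsto-z$. ∎

## 3. The comparison principle

For real $\theta$, let $H_\theta$ be the finite-dimensional space of functions with $u(h+1)=e^{i\theta}u(h)$. For $u,v\in H_\theta$ the product $\bar uv$ depends only on $\eta$, and we set $\langle u,v\rangle=E[\bar uv]$.

Exchanges preserve the Bernoulli measure, and $\sum_x\eta(x)(1-\eta(x+z))$ is even in $z$. Hence $J_z^*=J_{-z}$ and $S_w^*=S_w$ on $H_\theta$. We write $L^*$ for the generator with rates $p(-z)$ and $w$.

Let $\mathcal A$ be the set of real functions with $U(h+1)=U(h)+1$. The semigroups preserve both $H_\theta$ and $\mathcal A$. For $u$ in either class, put

$$d_z(u)^2=\sum_xE|\nabla_{x,z}u|^2,\qquad d=d_1.$$

Then $d_{-z}=d_z$, and $-\operatorname{Re}\langle u,J_zu\rangle=\frac12d_z(u)^2$ on $H_\theta$.

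A *positive form* is a finite sum

$$\mathcal B(u,v)=\sum_k\lambda_k\,\overline{\big(u(a_k')-u(a_k)\big)}\,\big(v(b_k')-v(b_k)\big),\qquad\lambda_k\ge0,\quad a_k\le a_k',\quad b_k\le b_k'\text{ in }\mathbb H.$$

It *represents* an operator $G$ if $\langle u,Gv\rangle=\mathcal B(u,v)$ for all $\theta$ and all $u,v\in H_\theta$. For example, $-S_w$ is represented by

$$\mathcal D_w(u,v)=\sum_xE\big[w_x\,\overline{\nabla_{x,1}u}\,\nabla_{x,1}v\big].$$

Write $\mathcal D$ for the case $w\equiv1$, which represents $-(J_1+J_{-1})$.

**Lemma 3.** *We have $d_{a+b}\le d_a+d_b$. The operator $zJ_1-J_z$ is represented by a positive form $\mathcal B_z$, and*

$$|\mathcal B_z(u,v)|\le z^2d(u)d(v)\qquad\text{for }u,v\in H_\theta\text{ or }u,v\in\mathcal A,\tag{1}$$

$$0\le\mathcal B_z(U,V)\le|z|\qquad\text{for increasing }U,V\in\mathcal A.\tag{2}$$

*Here all jump lengths are nonzero and at most $M/4$ in absolute value.*

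*Proof.* Read the occupations at the three sites $x,\ x+a,\ x+a+b$. A jump $h\to h^\sharp$ from $x$ to $x+a+b$ factors into two steps $h\to h^\flat\to h^\sharp$:

$$100\to010\to001,\qquad110\to101\to011.$$

Each path has one step of size $a$ and one of size $b$. Together the two paths use every possible jump $x\to x+a$, and every possible jump $x+a\to x+a+b$, exactly once. The Bernoulli weight is constant along each path. Minkowski's inequality now gives $d_{a+b}\le d_a+d_b$.

By the same counting, the contribution of one path to $\langle u,(J_a+J_b-J_{a+b})v\rangle$ is

$$\bar u(h)[v(h^\flat)-v(h)]+\bar u(h^\flat)[v(h^\sharp)-v(h^\flat)]-\bar u(h)[v(h^\sharp)-v(h)].$$

So this inner product equals

$$\mathcal T_{a,b}(u,v)=\sum_xE\Big[\eta(x)(1-\eta(x+a+b))\,\overline{\big(u(h^\flat)-u(h)\big)}\,\big(v(h^\sharp)-v(h^\flat)\big)\Big].$$

If $a$ and $b$ have the same sign, both steps move the height in the same direction, and $\mathcal T_{a,b}$ is a positive form. By telescoping, for $z\ge1$ we may take

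$$\mathcal B_z=\sum_{j=1}^{z-1}\mathcal T_{j,1},\qquad\mathcal B_{-z}=z\mathcal D+\sum_{j=1}^{z-1}\mathcal T_{-j,-1}.$$

Cauchy–Schwarz gives

$$|\mathcal T_{\pm j,\pm1}(u,v)|\le d_j(u)d(v)+d(u)d_j(v)\le2j\,d(u)d(v),$$

and (1) follows.

For (2), a jump takes $h$ to a height between $h-1$ and $h+1$. It therefore changes $U$ and $V$ by at most $1$. Also $U-h(0)$ depends only on $\eta$, so stationarity gives

$$\sum_xE|\nabla_{x,\pm1}U|=E[J_1U]=E[\eta(0)(1-\eta(1))]=\chi,$$

and likewise for $V$. In $\mathcal T_{\pm j,\pm1}$, bound the increment along the step of size $\pm j$ by $1$. This gives $\mathcal T_{\pm j,\pm1}(U,V)\le2\chi$. Similarly $\mathcal D(U,V)\le\chi$. Since $3\chi\le1$, (2) follows. ∎

Let $e_j$ be multiplication by $e^{i\theta_jh(x_j)}$. By stationarity and $\sum\theta_j=0$,

$$\Phi_L=\big\langle1,\ e_1e^{(t_2-t_1)L}e_2\cdots e^{(t_n-t_{n-1})L}e_n1\big\rangle.\tag{3}$$

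Given a second generator $L'$, define for $t_k<s<t_{k+1}$

$$v_s=e^{(t_{k+1}-s)L}e_{k+1}\cdots e^{(t_n-t_{n-1})L}e_n1,\qquad u_s=e^{(s-t_k)L'^*}\bar e_k\cdots e^{(t_2-t_1)L'^*}\bar e_11.$$

These lie in the same space $H_\theta$ and have modulus at most $1$. The function $\langle u_s,v_s\rangle$ extends continuously to $[t_1,t_n]$, with endpoint values $\Phi_L$ and $\Phi_{L'}$. Differentiating it gives

$$\Phi_L-\Phi_{L'}=\int_{t_1}^{t_n}\langle u_s,(L-L')v_s\rangle\,ds.\tag{4}$$

Write $\pi_x(h)=h(x)$.

**Proposition 4.** *Suppose that $L$ and $L'$ satisfy (M), and that $L-L'$ is represented by a positive form $\mathcal B$. Then*

$$\sigma_{L'}^2(t,y)-\sigma_L^2(t,y)=2\int_0^t\mathcal B\big(e^{sL'^*}\pi_0,\ e^{(t-s)L}\pi_y\big)\,ds\ \ge0,\tag{5}$$

$$|\Phi_L-\Phi_{L'}|\le\frac12\sum_{j<k}|\theta_j\theta_k|\,(\sigma_{L'}^2-\sigma_L^2)(t_k-t_j,x_k-x_j).\tag{6}$$

*Proof.* Apply (4) to $\mathbb E\,e^{i\theta(h_t(x+y)-h_0(x))}$. As $\theta\to0$,

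$$u_s=1+i\theta e^{sL'^*}\pi_x+O(\theta^2),\qquad v_s=1+i\theta e^{(t-s)L}\pi_{x+y}+O(\theta^2).$$

Since $\mathcal B$ involves only differences, the right side of (4) is

$$\theta^2\int_0^t\mathcal B\big(e^{sL'^*}\pi_x,e^{(t-s)L}\pi_{x+y}\big)ds+O(\theta^3).$$

The first-order terms show that the two means agree. The second-order terms give the identity in (5), and the same identity with $(\pi_0,\pi_y)$ replaced by $(\pi_x,\pi_{x+y})$. Both arguments of $\mathcal B$ are increasing by Lemma 2, so the integral is nonnegative.

Say that a real function $F$ *dominates* $f$ if $|f(h')-f(h)|\le F(h')-F(h)$ whenever $h\le h'$. Equivalently, $F-\operatorname{Re}(\omega f)$ is increasing for every complex $\omega$ with $|\omega|=1$. By Lemma 2, our semigroups preserve domination. If $F$ dominates $f$ and $|f|\le1$, then $F+|\theta|\pi_x$ dominates $e^{\pm i\theta\pi_x}f$.

By induction, $u_s$ and $v_s$ in (4) are dominated respectively by

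$$U_s=\sum_{j:\,t_j<s}|\theta_j|\,e^{(s-t_j)L'^*}\pi_{x_j},\qquad V_s=\sum_{k:\,t_k>s}|\theta_k|\,e^{(t_k-s)L}\pi_{x_k}.$$

The coefficients of $\mathcal B$ are nonnegative, so $|\mathcal B(u_s,v_s)|\le\mathcal B(U_s,V_s)$. Expand the right side, integrate the $(j,k)$ term over $(t_j,t_k)$, and use (5). This proves (6). ∎

Because $m=1$, we have $T-L=\sum_zp(z)(zJ_1-J_z)-S_w$. It is represented by

$$\mathcal B=\mathcal D_w+\sum_zp(z)\mathcal B_z.\tag{7}$$

Proposition 4 and Lemma 1 therefore prove **Theorem 2(a)**.

## 4. ASEP is close to TASEP

The next lemma is deterministic. It bounds the time that a forward walk and a backward walk spend together in an arbitrary common environment.

**Lemma 5.** *Let $q>0$ and $r=q+1$. Let $g_e:[0,t]\to[0,1]$, $e\in\mathbb Z$, be measurable. Suppose that $a(s)$ and $b(s)$ are probability vectors on $\mathbb Z$ satisfying*

$$\begin{aligned}\partial_sa_e&=rg_{e-1}a_{e-1}+qg_{e+1}a_{e+1}-(r+q)g_ea_e,\\-\partial_sb_e&=rg_{e+1}b_{e+1}+qg_{e-1}b_{e-1}-(r+q)g_eb_e.\end{aligned}\tag{8}$$

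*Write $[\![f]\!]=\int_0^t\sum_eg_ef_e\,ds$. Then*

$$[\![ab]\!]\le3\big(t/q+\log(1+t)\big)^{1/2}.$$

*Proof.* Assume $t>0$ and define

$$\alpha_e=\frac1r\sum_{j\ge0}(q/r)^ja_{e+j},\qquad\beta_e=\frac1r\sum_{j\ge0}(q/r)^jb_{e-1-j}.$$

These are probability vectors with entries at most $1/r$. We often omit the index $e$ and use a prime for the index $e+1$. Then

$$a=r\alpha-q\alpha',\qquad b=r\beta'-q\beta,$$

$$\partial_s\alpha_e=g_{e-1}a_{e-1}-g_ea_e,\qquad\partial_s\beta_e=g_{e-1}b_{e-1}-g_eb_e.$$

All four vectors are Lipschitz in time with values in $\ell^1$. This justifies the differentiations and summations by parts below.

*Step 1.* Let $\Theta_e=\sum_{j>e}\alpha_j\in[0,1]$. Then $\partial_s\Theta_e=g_ea_e$, $\Theta_{e-1}=\Theta_e+\alpha$ and $\Theta_{e+1}=\Theta_e-\alpha'$. Hence

$$\frac d{ds}\sum_e b_e\Theta_e^2=\sum_e g_eb_e\big[2\Theta_ea_e-r\Theta_{e-1}^2-q\Theta_{e+1}^2+(r+q)\Theta_e^2\big]=-\sum_e gb\,(r\alpha^2+q\alpha'^2).$$

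Since $0\le\sum b\Theta^2\le1$, we obtain

$$[\![b(r\alpha^2+q\alpha'^2)]\!]\le1.\tag{9}$$

*Step 2.* Summation by parts and the identity $\alpha'\beta'-\alpha\beta=(\alpha'b-\beta a)/r$ give

$$\begin{aligned}\frac d{ds}\sum_e\alpha^2\beta&=\sum_e g\big[2a(\alpha'\beta'-\alpha\beta)+b(\alpha'^2-\alpha^2)\big]\\&=\sum_e g\Big[-\frac2r\beta a^2-b(\alpha-\alpha')^2+\frac2rb\alpha'^2\Big].\end{aligned}$$

Use $0\le\sum\alpha^2\beta\le r^{-2}$ and (9) to get

$$W:=[\![\tfrac2r\beta a^2+b(\alpha-\alpha')^2]\!]\le\frac1{r^2}+\frac2{rq}\le\frac3{rq}.$$

Since $\beta'=(q\beta+b)/r$ and $a=\alpha+q(\alpha-\alpha')$,

$$\beta'a^2\le\frac qr\beta a^2+\frac{2q^2}rb(\alpha-\alpha')^2+\frac2rb\alpha^2.$$

Thus $[\![\beta'a^2]\!]\le2qW+2/r^2\le8/r$. Put $\kappa=1/(rt)$. As $[\![a^2]\!]\le t$,

$$[\![(\beta'+\kappa)a^2]\!]\le9/r.\tag{10}$$

*Step 3.* Let $F(x)=\int_0^x\log(1+y/\kappa)\,dy$. Then $0\le\sum_eF(\beta_e)\le\log(1+t)$, and

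$$\frac d{ds}\sum_eF(\beta_e)=\sum_e gb\,\log\frac{\beta'+\kappa}{\beta+\kappa}.$$

The inequalities $\log y\ge1-1/y$ and $\log(r/q)\le1/q$ give

$$\log\frac{\beta'+\kappa}{\beta+\kappa}\ge1-\frac{q(\beta+\kappa)}{r(\beta'+\kappa)}-\frac1q\ge\frac b{r(\beta'+\kappa)}-\frac1q.$$

Therefore

$$[\![b^2/(\beta'+\kappa)]\!]\le r\big(t/q+\log(1+t)\big).\tag{11}$$

Cauchy–Schwarz with (10) and (11) proves the lemma. ∎

For any of our generators, write $L^\nu=L+\nu(J_1+J_{-1})$. Thus $T^\nu$ is ASEP with right rate $1+\nu$ and left rate $\nu$.

**Proposition 6.** *On $\mathbb Z$, for all $\nu,t\ge0$ and $y\in\mathbb Z$,*

$$0\le\sigma_{T^\nu}^2(t,y)-\sigma_T^2(t,y)\le C_\rho\Big(\sqrt{\nu t}+\nu\sqrt{\log(1+t)}\Big).$$

*Proof.* On the ring, $T^q-T^{q+\delta}$ is represented by $\delta\mathcal D$. Divide (5) by $\delta$, let $\delta\to0$, and integrate in $q$:

$$\sigma_{T^\nu}^2(t,y)-\sigma_T^2(t,y)=2\int_0^\nu I(q)\,dq,\qquad I(q)=\int_0^t\sum_xE[\nabla_{x,1}U_s\,\nabla_{x,1}V_s]\,ds.\tag{12}$$

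Here $U_s=e^{s(T^q)^*}\pi_0$ and $V_s=e^{(t-s)T^q}\pi_y$.

When two ASEPs use the same clocks, the set where their heights differ can spread only one site at a time, at rate at most $1+2q$ in each direction. Consequently

$$0\le\nabla_{x,1}V_s\le\mathbb P\big(\mathrm{Poisson}(2(1+2\nu)t)\ge\operatorname{dist}(x,y)\big),\qquad0\le\nabla_{x,1}U_s\le1.$$

By the coupling of Lemma 1 and dominated convergence, (12) also holds on $\mathbb Z$.

Fix $q>0$ and $r=q+1$. Run the stationary ASEP $(\eta_s)_{0\le s\le t}$ on $\mathbb Z$. Its holes keep their order. Label their positions $y_e(s)$ increasingly, and put

$$g_e(s)=\mathbf 1\{y_{e+1}(s)=y_e(s)+1\}.$$

Add a particle at one of the holes, and evolve with the same clocks. The discrepancy is a second-class particle, and it always sits on a hole of $\eta$. Its label changes only through clocks on bonds joining two holes, and these clocks do not affect $\eta$. So, given the trajectory of $\eta$, the label is a Markov chain. It jumps $e\to e+1$ at rate $rg_e$ and $e+1\to e$ at rate $qg_e$.

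Let $\varphi_e(s)$ be the conditional probability that this particle, started on hole $e$ at time $s$, lies strictly to the right of $y$ at time $t$. Put $b_e=\varphi_{e+1}-\varphi_e$. The backward equation is

$$-\partial_s\varphi_e=rg_eb_e-qg_{e-1}b_{e-1}.$$

Thus $b$ solves the second equation in (8), and $b(t)$ is a point mass.

The time reversal of $\eta$ is ASEP with $r$ and $q$ exchanged. Let $\psi_e(s)$ be the corresponding probability for a second-class particle of the reversed process to lie strictly to the right of $0$ at time $0$. Put $a_e=\psi_{e+1}-\psi_e$. Then

$$\partial_s\psi_e=qg_ea_e-rg_{e-1}a_{e-1}.$$

Thus $a$ solves the first equation in (8), and $a(0)$ is a point mass. Both equations are Kolmogorov equations with bounded rates, so $a(s)$ and $b(s)$ are probability vectors.

An extra particle at $Q$ raises the height by $\mathbf 1_{(-\infty,Q)}$. Suppose $x$ and $x+1$ are holes of $\eta_s$, with labels $e$ and $e+1$, and evaluate the gradients at $\eta_s$ with a particle added at $x$. We get

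$$\nabla_{x,1}V_s=\mathbb E[b_e(s)\mid\eta_s],\qquad\nabla_{x,1}U_s=\mathbb E[a_e(s)\mid\eta_s].$$

The value of $b$ at this bond depends only on the trajectory after time $s$, and the value of $a$ only on the trajectory before it. They are therefore independent given $\eta_s$. Adding the particle multiplies the Bernoulli weight by $\rho/(1-\rho)$. Hence

$$I(q)=\frac\rho{1-\rho}\,\mathbb E[\![ab]\!]\le\frac{3\rho}{1-\rho}\Big(\sqrt{t/q}+\sqrt{\log(1+t)}\Big).$$

Integrate over $0<q<\nu$. ∎

## 5. Proof of Theorem 2(b)

Write $\varepsilon=\varepsilon_N$ and $\Gamma=\varepsilon\sqrt N$. All variances are evaluated at $(t,x)$. We first work on the ring.

The generator $L^\nu$ satisfies (M). The differences $T-L$ and $T^\nu-L^\nu$ are represented by the form $\mathcal B$ in (7), and $L-L^\nu$ is represented by $\nu\mathcal D$. By (5),

$$\sigma_T^2\le\sigma_L^2\le\sigma_{L^\nu}^2,\qquad0\le\sigma_{L^\nu}^2-\sigma_{T^\nu}^2=2\int_0^t\mathcal B(U_s,V_s)\,ds,\tag{13}$$

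where $U_s=e^{s(L^\nu)^*}\pi_0$ and $V_s=e^{(t-s)T^\nu}\pi_x$. These are increasing elements of $\mathcal A$. Use (1) for $|z|\le N$ and (2) for $|z|>N$:

$$\mathcal B(U_s,V_s)\le\Gamma\,d(U_s)d(V_s)+\Gamma/N.\tag{14}$$

Under $T^\nu$, the process $V_s(h_s)$ is a martingale with terminal value $h_t(x)$. The jumps from $\nu(J_1+J_{-1})$ contribute $2\nu\int_0^t d(V_s)^2ds$ to its expected quadratic variation. So

$$2\nu\int_0^td(V_s)^2ds\le\sigma_{T^\nu}^2\le\sigma_{L^\nu}^2.$$

Taking adjoints in (3) shows that $h_t(0)-h_0(x)$ has variance $\sigma_{L^\nu}^2$ under $(L^\nu)^*$. The same martingale argument gives $2\nu\int_0^td(U_s)^2ds\le\sigma_{L^\nu}^2$.

Combining these bounds with (13) and (14),

$$\sigma_{L^\nu}^2-\sigma_{T^\nu}^2\le\frac\Gamma\nu\,\sigma_{L^\nu}^2+\frac{2t\Gamma}N.\tag{15}$$

By Lemma 1, (15) and the variance inequalities in (13) hold on $\mathbb Z$.

Choose $\nu=\varepsilon^{2/3}\sqrt N$, so that $\Gamma/\nu=\varepsilon^{1/3}\le1/2$. By (T2) and the Bernoulli law of spatial increments, $\sigma_T^2\le CN$. By Proposition 6, $\sigma_{T^\nu}^2-\sigma_T^2\le CN\varepsilon^{1/3}$. For $\Delta=\sigma_{L^\nu}^2-\sigma_T^2$, (15) now gives

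$$\Delta\le\varepsilon^{1/3}(\Delta+CN)+2K\varepsilon N+CN\varepsilon^{1/3}.$$

Hence $\sigma_L^2-\sigma_T^2\le\Delta\le C(\rho,K)N\varepsilon^{1/3}$. ∎

## 6. Proof of Theorem 1

Fix finitely many space-time points, and a value of the argument of the joint characteristic function of $\mathfrak h_N$ at those points. Up to a deterministic phase, which is the same for TASEP, this characteristic function is some $\Phi_L$ with all $\theta_j=O(N^{-1/2})$. To arrange $\sum\theta_j=0$, add the point $(0,0)$, where the height vanishes. Denote this quantity by $\Phi_L^N$. We prove that

$$\Phi_L^N-\Phi_T^N\to0.\tag{16}$$

By (T1), this gives convergence of the finite-dimensional distributions. At each fixed time the spatial increments are those of a Bernoulli walk. Donsker's theorem then supplies tightness in the locally uniform topology.

**Step 1: rates satisfying (M).** Theorem 2 gives $|\Phi_L^N-\Phi_T^N|\le C\varepsilon_N^{1/3}$ for large $N$. This tends to zero by (A2).

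**Step 2: $p(\pm z)$ nonincreasing for $z\ge z_0$, and arbitrary $w$.** By (A1), $1$ is a finite sum of elements of $\pm\operatorname{supp}p$. Subadditivity of $d_z$ gives $\gamma>0$ such that, on all large rings and all $H_\theta$,

$$-\operatorname{Re}\langle u,Lu\rangle\ge\frac12\sum_zp(z)d_z(u)^2\ge\gamma\,d(u)^2.\tag{17}$$

The constant $\gamma$ depends only on finitely many values of $p$.

Choose an integer $\ell>\max(z_0,R)+1$ and let

$$S=\sum_{0<|z|<\ell}(\ell-|z|)J_z.$$

For real $\zeta\ge0$, the operator $L+\zeta S$ is a generator in our class. It has mean $1$ and satisfies (A2). For all sufficiently large $\zeta$ it also satisfies (M). So (16) holds for $L+\zeta S$ when $\zeta$ is large.

The operator $S$ is self-adjoint, and $0\le-\langle u,Su\rangle\le C_\ell\,d(u)^2$. By (17), $\operatorname{Re}\langle u,(L+\zeta S)u\rangle\le0$ throughout the complex half-plane

$$\Omega=\{\zeta:\operatorname{Re}\zeta>-\gamma/C_\ell\}.$$

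Thus $e^{t(L+\zeta S)}$ is a contraction on every $H_\theta$. The operators $e_j$ are isometries. Formula (3) therefore defines, on each large ring, a holomorphic function of $\zeta\in\Omega$ bounded by $1$.

By Lemma 1 these functions converge as $M\to\infty$ for real $\zeta\ge0$. By Vitali's theorem, $\Phi_{L+\zeta S}^N$ on $\mathbb Z$ extends to a holomorphic function on $\Omega$ bounded by $1$.

The functions $\zeta\mapsto\Phi_{L+\zeta S}^N-\Phi_T^N$ are uniformly bounded on $\Omega$ and tend to zero on a real half-line. By Vitali's theorem again, they tend to zero on all of $\Omega$. Taking $\zeta=0$ gives (16).

**Step 3: the general case.** Let $p^{(k)}$ equal $p$ on $|z|\le k$ and $p_0$ on $|z|>k$, with a nonnegative mass added at $1$ or $-1$ to restore the mean $1$. By (A3),

$$\omega_k:=\sum_zz^2|p(z)-p^{(k)}(z)|\le2\sum_{|z|>k}z^2|p(z)-p_0(z)|\longrightarrow0.$$

For large $k$, the law $p^{(k)}$ satisfies (A1) and (A2). Step 2 therefore applies to the generator $L^{(k)}$ with rates $p^{(k)}$ and $w$. Moreover, (17) holds for $L$ and all these $L^{(k)}$ with one constant $\gamma$.

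The means agree, so on the ring

$$L-L^{(k)}=-\sum_z\big(p(z)-p^{(k)}(z)\big)(zJ_1-J_z).$$

By (1), $|\langle u,(L-L^{(k)})v\rangle|\le\omega_k\,d(u)d(v)$.

Apply (4) with $L'=L^{(k)}$. On each interval $(t_j,t_{j+1})$, differentiate $\|u_s\|^2$ and $\|v_s\|^2$ and use (17). This shows that $\int d(u_s)^2ds$ and $\int d(v_s)^2ds$ over that interval are at most $1/(2\gamma)$. Hence

$$|\Phi_L^N-\Phi_{L^{(k)}}^N|\le\frac{n\,\omega_k}{2\gamma},$$

uniformly in $M$ and $N$. Let $M\to\infty$, then $N\to\infty$, then $k\to\infty$. This proves (16). ∎

## 7. Proofs of the Corollary and Theorem 3

**Proof of the Corollary.** For $w=0$, the basic coupling gives

$$\operatorname{Cov}(\eta_t(x),\eta_0(0))=\chi\,\mathbb P(Q_t=x).$$

Let $q_N=(Q_{\tau_N}-m(1-2\rho)\tau_N)/N$. Summing this identity over two intervals gives, for $y\in\mathbb R$ and $\delta>0$,

$$\operatorname{Cov}\big(\mathfrak h_N(1,y+\delta)-\mathfrak h_N(1,y),\ \mathfrak h_N(0,\delta)\big)=2\,\mathbb E(\delta-|q_N-y|)_++o(1).$$

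Both variables on the left are normalized Bernoulli sums, with bounded fourth moments. By Theorem 1 their covariance converges to the same limit as for TASEP.

Linear combinations of tent functions are dense in $C_0(\mathbb R)$. So the law of $q_N$ has the same vague limit as for TASEP. That limit is the Prähofer–Spohn probability distribution [FS, BFP], and hence the convergence is weak. ∎

**Proof of Theorem 3.** The jump law is unimodal with mean $m$, and

$$\varepsilon_N=N^{-1/2}+\frac2{m\sqrt N}\sum_{z\ge1}z^{-3/2}\min(z,N)\le N^{-1/2}+\frac8m.$$

By enlarging $C$ we may assume $m>64$, so that $\varepsilon_N\le1/8$ for large $N$. Summation by parts gives

$$\mathcal Y_{t/m}^{m,N}(f)=N^{-1/2}\sum_x\Big(h_{tN^{3/2}/m}(x)+\frac x2\Big)\Big(f\big(\tfrac{x+1}N\big)-f\big(\tfrac xN\big)\Big).$$

The coefficients of the heights sum to zero and are supported on $|x|\le CN$. Their absolute values sum to at most $N^{-1/2}\|f'\|_{L^1}$.

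By Theorem 2, the joint characteristic function of the variables $\mathcal Y_{t_j/m}^{m,N}(f_j)$ differs from its TASEP counterpart by at most

$$C\big(N^{-1/2}+8/m\big)^{1/3},$$

with $C$ independent of $m$ and $N$. The TASEP counterpart does not depend on $m$. Since $\chi=1/4$ and $tN^{3/2}/m=\sqrt2\,t\,\tau_N$, (T1) shows that it converges to the joint characteristic function of

$$-8^{-1/2}\int\mathfrak h(\sqrt2\,t_j,x)f_j'(x)\,dx=\mathcal Z_{t_j}(f_j).$$

Let $N\to\infty$ along the subsequence defining $\mathcal Y^m$. ∎
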